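\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cC{\mathcal{C}}
\def\cG{\mathcal{G}}
\def\cY{\mathcal{Y}}
\def\eu{\mathrm{e}}
\def\ex{\mathrm{ex}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\title{Sharp thresholds for combinatorial theorems\\ in sparse random sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the thresholds at which the theorems of Ramsey, Tur\'an and Szemer\'edi begin to hold in sparse random sets are sharp. For example, if $H$ is any graph that contains a cycle and $r\geq 2$, then the probability that every $r$-colouring of the edges of $G_{n,p}$ contains a monochromatic copy of $H$ passes from $o(1)$ to $1-o(1)$ while $p$ changes by a factor $1+o(1)$. This confirms a prediction of Friedgut, R\"odl, Ruci\'nski and Tetali, previously known only for certain strictly balanced graphs. We prove the same for every strictly balanced hypergraph whose two-colour threshold has the expected order, and in particular for complete hypergraphs. We also obtain sharp thresholds for Szemer\'edi's theorem and for Tur\'an's theorem in hypergraphs, the latter with no balance condition. For these theorems, this answers a question of Conlon and Gowers.
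\end{abstract}

\section{Introduction}

Many theorems of extremal combinatorics remain true when the complete graph, or the interval $[n]=\{1,\dots,n\}$, is replaced by a sparse random subset of itself. For the best known of them, the density at which this starts to happen has been determined up to a constant factor. The purpose of this paper is to show that the change from failure to success takes place within a factor $1+o(1)$.

Let us recall the statements concerned. We write $X_p$ for the random subset of a finite set $X$ that contains each element independently with probability $p$, and $G^{(k)}_{n,p}$ for the corresponding random $k$-uniform hypergraph, or \emph{$k$-graph}, on $[n]$. Given a $k$-graph $H$ with at least two edges, let
\[
m_k(H)=\max_{F\subset H,\ e_F\geq 2}\frac{e_F-1}{v_F-k},
\]
where $v_F$ and $e_F$ count the vertices and edges of $F$. We call a subgraph that attains the maximum a \emph{densest subgraph}, and $H$ is \emph{strictly $k$-balanced} if it has no densest subgraph other than itself. The Tur\'an density $\pi(H)$ is the limit of the largest density of an $H$-free $k$-graph on $n$ vertices.

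A $k$-graph $G$ is \emph{$(H,r)$-Ramsey} if each $r$-colouring of its edges has a monochromatic copy of $H$. It is \emph{$(H,\epsilon)$-Tur\'an} if no $H$-free subgraph has as many as $(\pi(H)+\epsilon)e_G$ edges. A set $U$ of integers is \emph{$(\delta,k)$-Szemer\'edi} if there is a $k$-term arithmetic progression in each of its subsets of size at least $\delta|U|$.

\begin{theorem}\label{known}
Let $H$ be a $k$-graph in which some two edges intersect, let $r\geq2$ and let $\epsilon>0$. There is a constant $C$ such that if $p\geq Cn^{-1/m_k(H)}$, then with high probability $G^{(k)}_{n,p}$ is $(H,r)$-Ramsey and $(H,\epsilon)$-Tur\'an. For $k\geq3$ and $\delta>0$ there is a constant $C$ such that if $p\geq Cn^{-1/(k-1)}$, then with high probability $[n]_p$ is $(\delta,k)$-Szemer\'edi.
\end{theorem}

The Ramsey statement for graphs is due to R\"odl and Ruci\'nski \cite{RR}. The rest was proved by Conlon and Gowers \cite{CG}, who assumed that $H$ is strictly $k$-balanced, and independently, without that assumption, by Schacht \cite{S} and by Friedgut, R\"odl and Schacht \cite{FRS}. Further proofs came from the method of containers \cite{BMS,ST,NS}. For recent work on the transference principle of \cite{CG}, see \cite{ABLM,N}.

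If $C$ is replaced by a small constant, then the Tur\'an and Szemer\'edi properties fail by a deletion argument. The Ramsey property also fails when $H$ is a graph with a cycle \cite{RR}, though for hypergraphs there are exceptions \cite{GNPSST}. Such assertions are known as \emph{0-statements}. What happens between the small constant and the large one?

\begin{definition}
A property of $X_p$, where $X$ depends on $n$, has a \emph{sharp threshold of order $\theta=\theta(n)$} if there is a function $c(n)$, bounded above and below by positive constants, such that for every $\gamma>0$
\[
\lim_{n\to\infty}\P(X_p\text{ has the property})=
\begin{cases}0&\text{if }p\leq(1-\gamma)c(n)\theta,\\ 1&\text{if }p\geq(1+\gamma)c(n)\theta.\end{cases}
\]
\end{definition}

The first question in the concluding section of \cite{CG} is whether the thresholds found there are sharp. For the Ramsey property the question is older. Friedgut and Krivelevich \cite{FKr} settled it for trees. Friedgut, R\"odl, Ruci\'nski and Tetali \cite{FRRT} proved sharpness for the triangle and two colours, and suggested that the following should be true.

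\begin{conjecture}\label{conj}
If $H$ is a graph that contains a cycle and $r\geq2$, then the property that $G_{n,p}$ is $(H,r)$-Ramsey has a sharp threshold.
\end{conjecture}

Building on work of Friedgut, H\`an, Person and Schacht \cite{FHPS} on van der Waerden's theorem, Schacht and Schulenburg \cite{SS} proved this when $r=2$ and $H$ is strictly 2-balanced and becomes bipartite on the removal of an edge. The strongest previous result is that of Friedgut, Kuperwasser, Samotij and Schacht \cite{FKSS}. They allow any number of colours, but $H$ must be strictly 2-balanced and must satisfy a homomorphism condition called \emph{collapsibility}, which holds for cliques and cycles but not, for example, for the Petersen graph. They also obtain sharp thresholds for the theorems of van der Waerden and Schur in cyclic groups.

We know of no earlier sharpness result for the Tur\'an and Szemer\'edi properties. These are not monotone, so the criterion of Friedgut \cite{F99}, which underlies the work just mentioned, does not apply to them.

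\subsection{The main results}

Our first theorem is that Conjecture \ref{conj} is true.

\begin{theorem}\label{graphs}
For every graph $H$ that contains a cycle and every $r\geq2$, the property that $G_{n,p}$ is $(H,r)$-Ramsey has a sharp threshold of order $n^{-1/m_2(H)}$.
\end{theorem}

For hypergraphs we must exclude the cases where the threshold is lower than expected.

\begin{definition}
A $k$-graph $H$ is \emph{tame} if there is $c>0$ such that, when $p=cn^{-1/m_k(H)}$, with high probability $G^{(k)}_{n,p}$ has a $2$-colouring with no monochromatic copy of any densest subgraph of $H$.
\end{definition}

\begin{theorem}\label{hypergraphs}
Let $H$ be a tame $k$-graph. Suppose either that $m_k(H)>1$ or that $H$ is strictly $k$-balanced with at least three edges. Then for every $r\geq2$ the property that $G^{(k)}_{n,p}$ is $(H,r)$-Ramsey has a sharp threshold of order $n^{-1/m_k(H)}$.
\end{theorem}

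For strictly $k$-balanced $H$, tameness is just the 0-statement for two colours, so it is a necessary condition when $r=2$. Nenadov, Person, \v Skori\'c and Steger \cite{NPSS} proved this 0-statement for the complete hypergraphs $K_t^{(k)}$ with $t>k\geq2$, so the theorem applies to all of them.

For the density theorems we need neither tameness nor a balance condition.

\begin{theorem}\label{turan}
Let $H$ be a $k$-graph in which some two edges intersect and let $0<\epsilon<1-\pi(H)$. Then the property that $G^{(k)}_{n,p}$ is $(H,\epsilon)$-Tur\'an has a sharp threshold of order $n^{-1/m_k(H)}$.
\end{theorem}

\begin{theorem}\label{szemeredi}
For every $k\geq3$ and $0<\delta<1$, the property that $[n]_p$ is $(\delta,k)$-Szemer\'edi has a sharp threshold of order $n^{-1/(k-1)}$.
\end{theorem}

We do not prove that the functions $c(n)$ in these theorems converge. We return to this in Section \ref{conclusion}.

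\subsection{A first description of the argument}

The proof of Theorem \ref{hypergraphs} starts and ends in the way that has been standard since \cite{F99}. If the threshold is not sharp, then there is a bounded graph $B$, a \emph{booster}, whose addition at a random place has a positive chance of making the random graph $Z$ Ramsey. One would like to deduce that a small proportion of extra random edges has the same effect, which gives a contradiction. The difficulty is that a colouring of $Z$ may have a global structure that obstructs $B$ in many places while leaving room for random edges. Collapsibility is used in \cite{FKSS} to exclude such structures.

Our first idea is to strengthen the booster. We show that there are many large sets $S$ of vertices such that \emph{every} placement of $B$ inside $S$ makes $Z$ Ramsey. This follows from the inequalities of Harris and of Efron and Stein, after conditioning on the edges that avoid $S$. The gain is that we may apply Ramsey's theorem inside $S$ and pass to a subset on which the global structure is invisible.

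The second idea is to use the extra random edges to tell us how to colour $B$. Given a colouring of $Z$ and the extra edges, we place each colour class of the extra edges in a dense container, almost anywhere in which a sufficiently sparse graph can safely be given that colour. Since no colour class contains $H$, there must be two containers that are both dense throughout a large part of a typical $S$. We then split $B$ into two sparse graphs and put one in each container. Containers were first used for sharp thresholds in \cite{FHPS}, but there and in \cite{FKSS} they serve to classify the colourings of $Z$. We take a union bound over all the colourings of $Z$ instead, and this is why we can do without strict balance.

For density theorems the argument is more direct. If we discard a small proportion of the random set, then some elements that were excluded from its largest $H$-free subset become isolated and can be put back. The extremal density is therefore strictly decreasing in $p$, and since it is concentrated, the threshold is sharp. Some work is needed to make sense of this when $H$ is not balanced.

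Section \ref{tools} collects three standard tools. Sections \ref{boosters} and \ref{sprinkling} develop the two ideas above, and Section \ref{colouring} combines them. Section \ref{density} contains the density theorems.

\subsection{Notation}

We identify a $k$-graph with its set of edges and ignore isolated vertices. Throughout, $H$ is a fixed $k$-graph in which some two edges intersect, and $n$ is large. Except in statements about arbitrary finite sets, $X$ is the set of $k$-subsets of $[n]$, and $G_p=X_p$. We put
\[
m=m_k(H),\qquad \theta=n^{-1/m},\qquad \nu=k-1/m,\qquad N=n^\nu=\theta n^k .
\]
For a non-empty $k$-graph $F$, let $f(F)=v_F-e_F/m$, so that $n^{v_F}\theta^{e_F}=n^{f(F)}$. Every non-empty subgraph $F$ of $H$ has $f(F)\geq\nu$, with equality exactly when $F$ is a single edge or a densest subgraph. In these cases we call $F$ \emph{tight}. Two edges with $u$ common vertices have $f=2\nu-u$, so $\nu\geq1$. We fix $\omega>0$ such that $f(F)>\nu+e_H\omega$ for every non-empty subgraph $F$ of $H$ that is not tight.

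\section{Three standard tools}\label{tools}

We use the container theorem \cite{BMS,ST} in the following form, which is contained in \cite[Corollary 3.6]{ST}.

\begin{theorem}\label{containers}
For every $h\geq2$ and $\eta>0$ there is a constant $A$ with the following property. Let $\cG$ be an $h$-uniform hypergraph on a set $V$, with average degree $d>0$, and let $0<\tau\leq1/A$. Suppose that for $2\leq j\leq h$ every set of $j$ vertices lies in at most $\tau^{j-1}d/A$ edges. Then there are at most $\exp(A\tau|V|\log(1/\tau))$ subsets of $V$, each containing at most $\eta|\cG|$ edges, such that every independent set lies in one of them.
\end{theorem}

The next lemma is a familiar consequence of Janson's inequality (see \cite{JLR}).

\begin{lemma}\label{packing}
For all $\delta,c>0$ there is $\lambda>0$ such that the following holds. Let $q\geq c\theta$, and let $Y\subset X$ admit at least $\delta n^{v_H}$ embeddings of $H$. Then, with probability at least $1-\eu^{-\lambda N}$, every $H$-free subgraph of $G_q$ omits at least $\lambda N$ edges of $G_q\cap Y$.
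\end{lemma}

\begin{proof}
The event is increasing, so let $q=c\theta$. The expected number of copies of $H$ in $G_{q/2}\cap Y$ is $\Omega(n^{f(H)})$. The expected number of ordered pairs of copies, possibly equal, with a common edge is $O(\sum_Fn^{2f(H)-f(F)})=O(n^{2f(H)}/N)$, where $F$ runs over the non-empty subgraphs of $H$. By Janson's inequality, $G_{q/2}\cap Y$ is $H$-free with probability at most $\eu^{-2\lambda N}$, for some $\lambda>0$.

If the event in the lemma fails, then deleting each edge of $G_q\cap Y$ with probability $1/2$ leaves an $H$-free graph with probability at least $2^{-\lambda N}$. So it fails with probability at most $2^{\lambda N}\eu^{-2\lambda N}\leq\eu^{-\lambda N}$.
\end{proof}

Finally, we need a bound of Erd\H os and Tetali \cite{ET}, which follows by counting disjoint subfamilies of size $\lceil t\rceil$. When the sets are singletons it is the usual binomial tail estimate.

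\begin{lemma}\label{disjoint}
Suppose that $X_p$ contains in expectation at most $M$ members of some family of subsets of $X$. Then for every $t>0$ the probability that it contains at least $t$ pairwise disjoint members is at most $(\eu M/t)^t$.
\end{lemma}

\section{From one booster to a clique of boosters}\label{boosters}

From here to the end of Section \ref{colouring}, $H$ and $r$ are as in Theorem \ref{hypergraphs}. A colouring with colours from $[r]$ is \emph{good} if it has no monochromatic copy of $H$. We write $\cR$ for the set of subgraphs of $X$ with no good colouring, and $\mu(p)=\P(G_p\in\cR)$.

Our starting point is Bourgain's theorem from the appendix to \cite{F99}, which holds for any increasing family $\cR$ of subsets of a finite set.

\begin{theorem}\label{bourgain}
For all $\alpha,K>0$ there are $b,\beta>0$ such that the following holds for all sufficiently small $p$. Suppose that $\alpha\leq\mu(p)\leq1-\alpha$ and $p\mu'(p)\leq K$. Call a set $B$ a \emph{booster} if $|B|\leq b$ and $\P(X_p\cup B\in\cR)\geq\mu(p)+\beta$. Then $X_p$ contains a booster with probability at least $\beta$.
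\end{theorem}

Since the theorem is stated in several ways in the literature, we indicate how this form follows from \cite[Section 10.5]{OD}. Let $g$ be the $\pm1$-valued indicator of $\cR$, which has variance at least $2\alpha$ and total influence at most $4K$, and let $g^{=S}$ be the terms of its orthogonal decomposition. It is shown there that each point $x$ can be assigned a family $\mathcal F_x$ of boundedly many sets of bounded size such that $\E\sum_{S\notin\mathcal F_x}g^{=S}(x)^2\leq\alpha$. All bounds here depend only on $\alpha$ and $K$. As $|g^{=S}|\leq2^{|S|}$, with probability $\Omega(1)$ there is a non-empty bounded $S$ with $|g^{=S}(x)|=\Omega(1)$. By inclusion--exclusion there is then $T\subset S$ such that conditioning on the coordinates of $x$ in $T$ changes the mean of $g$ by $\Omega(1)$. Conditioning only on the elements of $T$ that are present alters this by $O(p)$, and can only increase the mean. These elements form a booster.

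\subsection{Fatal patterns}

It will be convenient to record, along with a booster, the way in which we intend to colour it.

\begin{definition}
A \emph{pattern} is a pair $P=(P_1,P_2)$ of edge-disjoint $k$-graphs such that
\begin{enumerate}
\item[(i)] neither $P_1$ nor $P_2$ contains a copy of a densest subgraph of $H$;
\item[(ii)] any two edges of $P_1\cup P_2$ have fewer than $\nu$ common vertices.
\end{enumerate}
A copy $(P_1',P_2')$ of $P$ in $X$ is \emph{fatal} for $Z\subset X$ if, for every good colouring $\chi$ of $Z$ and all distinct colours $i$ and $j$, at least one of $\chi^{-1}(i)\cup P_1'$ and $\chi^{-1}(j)\cup P_2'$ contains a copy of $H$. A set $S\subset[n]$ is \emph{$P$-fatal} for $Z$ if every copy of $P$ with vertices in $S$ is fatal for $Z$.
\end{definition}

Fatality is preserved when edges are added to $Z$, and every copy is fatal if $Z\in\cR$. By symmetry, all copies of $P$ have the same probability of being fatal for $G_p$.

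\begin{lemma}\label{pattern}
Let $\alpha,K>0$. Suppose that along an infinite sequence of values of $n$ we have $p=\Theta(\theta)$ with $\alpha\leq\mu(p)\leq1-\alpha$ and $p\mu'(p)\leq K$. Then there are a pattern $P$ and $\beta>0$ such that, along a subsequence, each copy of $P$ is fatal for $G_p$ with probability at least $\mu(p)+\beta$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{bourgain}. Being a booster depends only on isomorphism type, and there are boundedly many types. So, along a subsequence, there is a fixed booster $B$ such that $G_p$ contains a copy of $B$ with probability $\Omega(1)$. By deleting edges at random, we see that the same is true of $G_{c\theta}$ for every constant $c>0$. Since $H$ is tame, $B$ is therefore a disjoint union $B_1\cup B_2$, where neither part contains a densest subgraph of $H$. In particular, $B$ has a good colouring.

Suppose first that $m>1$. Then $\nu>k-1$, so $(B_1,B_2)$ is a pattern. If a copy of it is not fatal for $Z$, witnessed by $\chi$, $i$ and $j$, then we get a good colouring of $Z\cup B$ by giving $B_1$ colour $i$ and $B_2$ colour $j$, and using $\chi$ elsewhere. The lemma follows in this case, which is the only one needed for Theorem \ref{graphs}.

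Now suppose that $H$ is strictly $k$-balanced and $e_H\geq3$. Thus $f(H)=\nu$, while $f(D)>\nu$ for every proper subgraph $D$ with at least two edges. The edges of $B$ may overlap too much for (ii), so we shall use instead the edges through which $B$ interacts with $Z=G_p$.

Fix a copy of $B$ in $X$. Call $Q\subset X$ a \emph{petal} if, for some edge $e\in B\setminus Q$, called its root, $Q\cup\{e\}$ is a copy of $H$ and $V(Q)\cap V(B)\subset e$. A petal has $v_H-k$ vertices outside $V(B)$, and each of its edges contains one of them. The expected number of petals in $Z$ is $O(n^{v_H-k}p^{e_H-1})=O(1)$. We claim that with high probability
\begin{enumerate}
\item[(a)] $Z\cap B=\emptyset$;
\item[(b)] every copy of $H$ in $Z\cup B$ that lies in neither $Z$ nor $B$ contains a petal that lies in $Z$;
\item[(c)] distinct petals in $Z$ have no common vertex outside $V(B)$.
\end{enumerate}
The first claim is clear. For the other two we use two estimates. A given proper subgraph $D$ with at least two edges has in expectation $O(n^{f(H)-f(D)})=o(1)$ extensions to a copy of $H$ by new random edges. A given edge has in expectation $O(n^{v_H-k-1}p^{e_H-1})=o(1)$ such extensions that pass through a given further vertex. For (b), apply these with $D$ the intersection of the copy with $B$. For (c), condition on one petal $Q$ being present, and count the petals $Q'\neq Q$, with root $e'$, by taking $D=(Q\cap Q')\cup\{e'\}$.

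It follows that, for some constant $L$, with probability $\Omega(1)$ we have $Z\notin\cR$ and $Z\cup B\in\cR$, statements (a)--(c) hold, and $Z$ contains at most $L$ petals. Passing to a subsequence, we may also insist that the system of petals in $Z$ has a given isomorphism type, where isomorphisms fix $V(B)$ pointwise. If this type has $l$ petals, then there are at most $n^{l(v_H-k)}$ systems of that type, each present with probability $p^{l(e_H-1)}$. The product of these numbers is $O(1)$. Hence there is one system, with union $J$, such that, conditional on $J\subset Z$, the following has probability $\Omega(1)$:
\begin{equation}\label{event}
Z\notin\cR,\quad Z\cup B\in\cR,\quad\text{(a) and (b) hold, and the petals in $Z$ are those of the system.}
\end{equation}
The conditioned graph can be written as $Z_0\cup J$, with $Z_0$ distributed as $G_p$. The petals of the system are edge-disjoint and have at least two edges each, so we can partition $J$ into $J_1$ and $J_2$ in such a way that every petal meets both.

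When (\ref{event}) holds, $Z_0\notin\cR$ and $(J_1,J_2)$ is fatal for $Z_0$. Indeed, otherwise $Z$ would have a good colouring in which $J_1$ and $J_2$ have different colours, so that no petal is monochromatic. By (a) and (b), this would combine with a good colouring of $B$ to give a good colouring of $Z\cup B$. Thus $(J_1,J_2)$ is fatal for $G_p$ with probability $\mu(p)+\Omega(1)$.

It remains to check that $(J_1,J_2)$ is a pattern. Both (i) and (ii) follow if $f(F)>\nu$ for every $F\subset J$ with at least two edges. Let $Q_1,Q_2,\dots$ be the non-empty intersections of $F$ with the petals, and let $e_1,e_2,\dots$ be the corresponding roots. Counting the vertices of $Q_1$, and the vertices of the other $Q_i$ outside $V(B)$, gives
\[
f(F)\geq f(Q_1)+\sum_{i\geq2}\bigl(f(Q_i\cup\{e_i\})-\nu\bigr)\geq\nu.
\]
Suppose that $f(F)=\nu$. As the order of the $Q_i$ is arbitrary, each is a tight proper subgraph of $H$, and so a single edge. There are therefore at least two of them, and $Q_2\cup\{e_2\}$ is a tight subgraph with two edges, which is impossible.
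\end{proof}

\subsection{Making every copy fatal}

Harris's inequality shows at once that many copies of $P$ are simultaneously fatal with positive probability. By itself this is useless, since it might happen only when $G_p\in\cR$. The point of the next lemma is that the edges meeting a bounded set of vertices have almost no effect on whether $G_p\in\cR$, but they provide all the randomness that is needed.

\begin{lemma}\label{clique}
Suppose that $p\mu'(p)\leq K$ and that each copy of a pattern $P$ is fatal for $G_p$ with probability at least $\mu(p)+\beta$, where $\beta>0$. Then for every set $S$ of $s\geq v_P$ vertices,
\[
\P(G_p\notin\cR\text{ and $S$ is $P$-fatal for }G_p)\geq\beta^{s!+1}-ksK/n.
\]
\end{lemma}

\begin{proof}
Let $Z^*$ consist of the edges of $G_p$ that are disjoint from $S$. Let $a=\P(G_p\in\cR\mid Z^*)$, and let $\kappa$ be the probability, given $Z^*$, that a particular copy of $P$ inside $S$ is fatal. Permutations of $S$ fix $Z^*$, so $\kappa$ does not depend on the copy. We have $\kappa\geq a$ and $\E(\kappa-a)\geq\beta$.

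An edge is \emph{pivotal} if its presence or absence decides whether $G_p\in\cR$. By Russo's formula and symmetry, each edge is pivotal with probability $\mu'(p)/|X|$. At most $ks|X|/n$ edges meet $S$, so the Efron--Stein inequality, applied conditionally on $Z^*$, gives
\[
\E\,a(1-a)\leq\frac{ks|X|}{n}\cdot p(1-p)\cdot\frac{\mu'(p)}{|X|}\leq\frac{ksK}{n}.
\]

There are at most $s!$ copies of $P$ inside $S$, and the fatality of each is an increasing function of the edges that meet $S$. By Harris's inequality, $S$ is $P$-fatal with conditional probability at least $\kappa^{s!}$. The conditional probability of the event in the lemma is therefore at least
\[
\max\{0,\kappa^{s!}-a\}\geq(1-a)(\kappa^{s!}-a)\geq(\kappa-a)^{s!+1}-a(1-a).
\]
Now take expectations and apply Jensen's inequality.
\end{proof}

\section{Many fatal sets can be replaced by random edges}\label{sprinkling}

Fix a pattern $P$ and let $t=\max\{v_P,v_H\}$. Choose $s$ so that every colouring of the $k$-subsets of $[s]$ with $2^r$ colours has a monochromatic set of size $t$. Given $Z\subset X$, let $\cS=\cS(Z)$ be the set of sequences $x\in[n]^s$ whose terms are distinct and form a $P$-fatal set for $Z$. For $e\subset[s]$ we write $x(e)=\{x_a:a\in e\}$, and we use the same notation for $k$-graphs on $[s]$. In this section we prove the following statement, in which $Z$ is not random.

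\begin{proposition}\label{sprinkle}
Let $\sigma,c,C>0$ and $q=c\theta$. If $|Z|\leq CN$ and $|\cS(Z)|\geq\sigma n^s$, then $\P(Z\cup G_q\in\cR)=1-o(1)$, uniformly in $Z$.
\end{proposition}

\subsection{Containers for the colour classes}

Call a non-empty subgraph of $H$ \emph{light} if it contains no densest subgraph of $H$. Given $\Gamma\subset X$, which will be a colour class of $Z$, say that a set $D$ of edges is \emph{$\Gamma$-blocked} if $D\cup\Gamma$ contains a copy of $H$.

\begin{lemma}\label{blocked}
Let $\eta>0$. For every $\Gamma\subset X$ there is a collection $\cC(\Gamma)$ of subsets of $X$, of size $\eu^{o(N)}$ uniformly in $\Gamma$, with the following properties. Every $I\subset X$ such that $I\cup\Gamma$ is $H$-free lies in a member of $\cC(\Gamma)$. For each light $D$, every member of $\cC(\Gamma)$ contains at most $\eta n^{v_D}$ copies of $D$ that are $\Gamma$-blocked.
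\end{lemma}

\begin{proof}
It is enough to treat each light $D$ separately and take intersections. Note that $I$ contains no blocked set. If $D$ is a single edge, take the set of edges that are not blocked. If there are at most $\eta n^{v_D}$ blocked copies of $D$ altogether, take $X$.

Otherwise the blocked copies form an $e_D$-uniform hypergraph on $X$, with average degree $d\geq\eta n^{v_D-k}$, in which $I$ is independent. A set $F$ of $j\geq2$ edges in a copy of $D$ is not tight. So the number of copies that contain it is
\[
O(n^{v_D-v_F})=O(dn^{k-v_F})=O\bigl(d\theta^{j-1}n^{\nu-f(F)}\bigr)=o(d\tau^{j-1}),
\]
where $\tau=\theta n^{-\omega}$. Theorem \ref{containers} now gives a suitable collection of size $\exp(O(Nn^{-\omega}\log n))$.
\end{proof}

\subsection{A counting lemma relative to the fatal sets}

We want to find members of $\cS$ on which a copy of $P$ has its two parts in two given containers. We know nothing about $\cS$ except its size, so we use a weak regularity lemma, in the manner of Frieze and Kannan \cite{FrK}, whose test sets are built from $\cS$. What matters is that there are few possible partitions.

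\begin{lemma}\label{counting}
Let $\xi>0$. There is a collection $\cY$ of $\eu^{o(N)}$ subsets of $X$, depending only on $\cS$ and $\xi$, with the following property. For any $C_1,\dots,C_r\subset X$ there is a partition of $X$ such that every union of cells belongs to $\cY$ and the following holds. Let $g_i(y)$ be the density of $C_i$ in the cell that contains $y$. Then for every copy $(P_1',P_2')$ of $P$ with vertices in $[s]$, and all $i,j\in[r]$, the number of $x\in\cS$ with $x(P_1')\subset C_i$ and $x(P_2')\subset C_j$ differs by at most $\xi n^s$ from
\begin{equation}\label{sum}
\sum_{x\in\cS}\ \prod_{e\in P_1'}g_i(x(e))\prod_{e\in P_2'}g_j(x(e)).
\end{equation}
\end{lemma}

\begin{proof}
Let $u\leq k-1$ be the largest integer less than $\nu$. Choose a $k$-subset $e$ of $[s]$, fix values $x_a$ for $a\notin e$, and choose a set $A_w\subset[n]^w$ for each $u$-subset $w$ of $e$. The corresponding \emph{test set} consists of all $(x_a)_{a\in e}$ such that $x\in\cS$ and $(x_a)_{a\in w}\in A_w$ for every $w$. If we split a test set according to the relative order of the $k$ coordinates, we obtain $k!$ sets, each of which can be identified with a subset of $X$. We call these \emph{test graphs}. There are $\exp(O(n^u+\log n))=\eu^{o(N)}$ of them.

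Put $\xi'=2^{-s}\xi$ and start with the trivial partition. If some test graph $T$ and some $i$ satisfy $|\sum_{y\in T}(1_{C_i}-g_i)(y)|>\xi'|X|$, then refine the partition by $T$. By the Cauchy--Schwarz inequality and orthogonality, this increases $|X|^{-1}\sum_i\sum_yg_i(y)^2$ by at least $\xi'^2$. That quantity is at most $r$, so the process stops after at most $r/\xi'^2$ steps. We may therefore let $\cY$ consist of all unions of cells of partitions generated by at most $r/\xi'^2$ test graphs. When the process stops, each $1_{C_i}-g_i$ has sum at most $k!\,\xi'|X|\leq\xi'n^k$ in modulus over every test set.

Now replace the factors $g_i$ and $g_j$ in (\ref{sum}) by $1_{C_i}$ and $1_{C_j}$, one at a time. When we replace the factor belonging to $e$, fix the coordinates outside $e$. By property (ii) of a pattern, every other factor then depends on at most $u$ coordinates, so their product has the form $\prod_w\phi_w((x_a)_{a\in w})$, with each $\phi_w$ taking values in $[0,1]$. Each $\phi_w$ is an average of characteristic functions of sets. The error is thus an average of sums over test sets, and is at most $\xi'n^k$. There are $n^{s-k}$ ways to fix the other coordinates and at most $2^s$ factors, which proves the lemma.
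\end{proof}

\subsection{The proof of Proposition \ref{sprinkle}}

The order in which the constants are chosen is important. Let $\delta=\sigma/(2rs^{v_H})$, and let $\lambda$ be given by Lemma \ref{packing} for $\delta$ and $c$. Choose $0<\gamma<1$ so small that $(\eu r\gamma c/\lambda)^\lambda\leq r^{-C}/2$. Finally, set
\[
\xi=\frac{\sigma\gamma^{2^s}}{6r^2s!},\qquad\eta=\frac{\xi}{2^{2^s}v_H!},
\]
and take the collections $\cC(\Gamma)$ and $\cY$ from Lemmas \ref{blocked} and \ref{counting}. None of these depends on $G_q$. We claim that with high probability $G_q$ has the following two properties.
\begin{enumerate}
\item[P1.] If $Y\in\cY$ admits at least $\delta n^{v_H}$ embeddings of $H$, then every $H$-free subgraph of $G_q$ omits at least $\lambda N$ edges of $G_q\cap Y$.
\item[P2.] Let $\chi$ be an $r$-colouring of $Z$, let $C_i\in\cC(\chi^{-1}(i))$ for each $i$, let $Y\in\cY$ and let $a\in[r]$. If $W=Y\cap\bigcup_{i\neq a}C_i$ has at most $r\gamma n^k$ elements, then $|G_q\cap W|<\lambda N$.
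\end{enumerate}
Property P1 follows from Lemma \ref{packing} and a union bound. In P2 there are at most $r^{CN}\eu^{o(N)}$ sets $W$. By Lemma \ref{disjoint}, each fails with probability at most $(\eu r\gamma c/\lambda)^{\lambda N}\leq r^{-CN}2^{-N}$. This proves the claim.

Suppose that P1 and P2 hold and that $Z\cup G_q$ has a good colouring. Let $\chi$ be its restriction to $Z$. For each $i$, the edges of $G_q$ of colour $i$ lie in some $C_i\in\cC(\chi^{-1}(i))$. Apply Lemma \ref{counting} to $C_1,\dots,C_r$, and give each $y\in X$ the list of colours
\[
\Lambda(y)=\{i:g_i(y)\geq\gamma\}.
\]
For each colour $a$, let $Y_a$ be the set of $y$ with $\Lambda(y)\subset\{a\}$. This is a union of cells, so $Y_a\in\cY$, and $|Y_a\cap C_i|\leq\gamma|X|$ for every $i\neq a$. By P2, fewer than $\lambda N$ edges of $G_q\cap Y_a$ have a colour other than $a$. The edges of colour $a$ form an $H$-free graph, so P1 tells us that $Y_a$ admits fewer than $\delta n^{v_H}$ embeddings of $H$.

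It follows that at most $rs^{v_H}\delta n^s=\sigma n^s/2$ members of $\cS$ span a copy of $H$ in some $Y_a$. Let $x$ be any other member of $\cS$, and colour each $k$-subset $e$ of $[s]$ with the list $\Lambda(x(e))$. By the choice of $s$, there is a set of size $t$ on which the list is constant. As $t\geq v_H$, this list is not contained in any $\{a\}$, so it contains two distinct colours $i$ and $j$. As $t\geq v_P$, the set contains a copy $(P_1',P_2')$ of $P$.

There are at most $r^2s!$ choices for the colours and the copy, so one choice serves for at least $\sigma n^s/(2r^2s!)$ sequences $x$. For this choice the sum (\ref{sum}) is at least $3\xi n^s$. Hence at least $2\xi n^s$ sequences $x\in\cS$ satisfy $x(P_1')\subset C_i$ and $x(P_2')\subset C_j$.

Discard $x$ if $x(P_1')$ contains a $\chi^{-1}(i)$-blocked copy of a light graph, or if $x(P_2')$ contains a $\chi^{-1}(j)$-blocked one. There are at most $2^{2^s}$ subgraphs of $P_1'$ or $P_2'$ to consider, and by Lemma \ref{blocked} each accounts for at most $v_H!\,\eta n^s$ sequences. So we discard at most $\xi n^s$ sequences, and some $x$ remains.

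Suppose that $\chi^{-1}(i)\cup x(P_1')$ contains a copy of $H$. Since $\chi$ is good, the set $D$ of edges of this copy that lie in $x(P_1')$ is non-empty. It is a copy of a light graph, by property (i) of a pattern, and it is $\chi^{-1}(i)$-blocked, so $x$ would have been discarded. Thus $\chi^{-1}(i)\cup x(P_1')$ is $H$-free, and similarly so is $\chi^{-1}(j)\cup x(P_2')$. We have found a copy of $P$ that is not fatal, contradicting the fact that $x\in\cS$. \hfill$\square$

\section{Colouring results}\label{colouring}

\begin{proof}[Proof of Theorem \ref{hypergraphs}]
Define $\hat p$ by $\mu(\hat p)=1/2$. Theorem \ref{known} and tameness show that $\hat p=\Theta(\theta)$. Suppose that the conclusion fails for $c(n)=\hat p/\theta$. Since $\mu$ is increasing, there are then $\alpha,\epsilon>0$ and, for infinitely many $n$, a number $p_0=\Theta(\theta)$ such that $\alpha\leq\mu\leq1-\alpha$ throughout $[p_0,\eu^{2\epsilon}p_0]$.

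Let $K=1/\epsilon$, and choose $p$ in this interval to maximize $\mu(p)-K\log p$. Comparison with $p_0$ shows that $p<\eu^\epsilon p_0$. Therefore
\begin{equation}\label{slow}
\mu(p+q)\leq\mu(p)+Kq/p\qquad\text{whenever }0\leq q\leq\epsilon p,
\end{equation}
and in particular $p\mu'(p)\leq K$.

Pass to the subsequence, and take the pattern $P$ and constant $\beta$, given by Lemma \ref{pattern}. Define $s$ as in Section \ref{sprinkling}, and let $\sigma=\beta^{s!+1}/4$ and $Z=G_p$. By Lemma \ref{clique},
\[
\E\bigl(1_{Z\notin\cR}\,|\cS(Z)|/n^s\bigr)\geq4\sigma-o(1).
\]
So with probability at least $3\sigma-o(1)$ we have $Z\notin\cR$, $|\cS(Z)|\geq\sigma n^s$ and $|Z|\leq2p|X|=O(N)$.

Choose a constant $c>0$ so small that $q=c\theta$ is at most $\min\{\epsilon,\sigma/K\}p$, and add an independent copy of $G_q$ to $Z$. The union is a binomial random $k$-graph with edge probability at most $p+q$. Proposition \ref{sprinkle} gives $\mu(p+q)\geq\mu(p)+3\sigma-o(1)$, whereas (\ref{slow}) gives $\mu(p+q)\leq\mu(p)+\sigma$. This is a contradiction.
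\end{proof}

To deduce the result for graphs, we need the 0-statement for several forbidden graphs at once. This was proved by Kuperwasser and Samotij \cite{KS}, in the stronger setting of list colourings.

\begin{theorem}\label{families}
Let $\mathcal F$ be a finite family of graphs, and suppose that $m=\min_{F\in\mathcal F}m_2(F)>1$. There is $c>0$ such that if $p\leq cn^{-1/m}$, then with high probability $G_{n,p}$ has a $2$-colouring with no monochromatic copy of any member of $\mathcal F$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{graphs}]
If $H$ contains a cycle, then $m_2(H)>1$. Every densest subgraph $F$ has $m_2(F)=m_2(H)$, so $H$ is tame by Theorem \ref{families}. Now apply Theorem \ref{hypergraphs}.
\end{proof}

\section{Density results}\label{density}

\subsection{A criterion for sharpness}

In this subsection and the next, $X=X(n)$ is any sequence of finite sets, and $\theta=\theta(n)$ is any function with $\theta\to0$ and $\theta|X|\to\infty$. Suppose that certain subsets of $X$ are called \emph{free}, that the empty set is free, and that subsets of free sets are free. Let $\ex(U)$ be the size of the largest free subset of $U$, and let
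\[
\phi(p)=\frac{\E\,\ex(X_p)}{p|X|}.
\]
The function $\phi$ is continuous. It is also non-increasing, as one sees by intersecting a largest free subset of $X_p$ with a random subset of $X_p$. Changing one element changes $\ex$ by at most 1, so by the Efron--Stein inequality $\ex(X_p)$ has variance at most $p|X|$. Consequently,
\begin{equation}\label{concentration}
\ex(X_p)/|X_p|-\phi(p)\to0\quad\text{in probability whenever }p|X|\to\infty.
\end{equation}
All that could prevent a sharp threshold is a nearly flat stretch in the graph of $\phi$.

\begin{lemma}\label{criterion}
Let $0<\rho_0<\rho<1$, and suppose that the following hold.
\begin{enumerate}
\item[(i)] $\phi(p)\to1$ whenever $p=o(\theta)$.
\item[(ii)] There is $C_0$ such that if $p=C_0\theta$, then $\ex(X_p)\leq\rho_0|X_p|$ with high probability.
\item[(iii)] For all $0<c<C$ and $0<\gamma<1/2$ there is $\kappa>0$ such that, for large $n$, we have $\phi((1-\gamma)p)\geq\phi(p)+\kappa$ whenever $c\theta\leq p\leq C\theta$ and $\rho_0\leq\phi(p)\leq\rho$.
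\end{enumerate}
Then the property that $\ex(X_p)<\rho|X_p|$ has a sharp threshold of order $\theta$.
\end{lemma}

\begin{proof}
By (i), (ii) and (\ref{concentration}), there is $\hat p=\Theta(\theta)$ with $\phi(\hat p)=\rho$. Applying (iii) at $\hat p$ and at $\hat p/(1-\gamma)$, we find that
\[
\phi((1-\gamma)\hat p)\geq\rho+\kappa\qquad\text{and}\qquad\phi(\hat p/(1-\gamma))\leq\max\{\rho_0,\rho-\kappa\}.
\]
When $p|X|\to\infty$, the result now follows from (\ref{concentration}) and the monotonicity of $\phi$. If $p|X|$ is bounded, then (i) gives $\E(|X_p|-\ex(X_p))\to0$, so the property fails with high probability, as it should.
\end{proof}

Our means of verifying (iii) is the following observation. If $\cG$ is a family of subsets of $X$, call an element of $U\subset X$ \emph{isolated in $U$} if it belongs to no member of $\cG$ contained in $U$. Write $\Sigma(U)$ for the sum of the sizes of the members of $\cG$ contained in $U$.

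\begin{lemma}\label{isolated}
Suppose that all members of $\cG$ have size at least $2$. Let $W\subset U\subset X$, let $U'=U_{1-\gamma}$ and let $L\geq1$. Then the expected number of elements of $W\cap U'$ that are isolated in $U'$ is at least $(1-\gamma)\gamma^L(|W|-\Sigma(U)/L)$.
\end{lemma}

\begin{proof}
All but at most $\Sigma(U)/L$ elements $y$ of $W$ lie in at most $L$ members of $\cG$ inside $U$. For such a $y$, choose from each of these members an element other than $y$. With probability at least $(1-\gamma)\gamma^L$, we keep $y$ and discard all the chosen elements.
\end{proof}

\subsection{Szemer\'edi's theorem and its relatives}

If a typical element of the random set lies in a bounded number of forbidden configurations, then nothing more is needed.

\begin{theorem}\label{bounded}
Let $h\geq2$ and let $\cG=\cG(n)$ be an $h$-uniform hypergraph on $X$ with $\theta^{h-1}|\cG|=O(|X|)$. Call a set free if it contains no edge of $\cG$. If $0<\rho_0<\rho<1$ and condition (ii) of Lemma \ref{criterion} holds, then the property that $\ex(X_p)<\rho|X_p|$ has a sharp threshold of order $\theta$.
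\end{theorem}

\begin{proof}
Deleting an element from each edge gives $\phi(p)\geq1-O((p/\theta)^{h-1})$, which is (i). For (iii), let $U=X_p$ and $U'=U_{1-\gamma}$. Since $p\leq C\theta$, we have $\E\Sigma(U)\leq Ap|X|$ for some constant $A$. Let $I$ be a largest free subset of $U$, and let $W=U\setminus I$. The set $I\cap U'$ remains free when we add to it all the elements of $W\cap U'$ that are isolated in $U'$. Applying Lemma \ref{isolated}, taking expectations and dividing by $(1-\gamma)p|X|$, we obtain
\[
\phi((1-\gamma)p)\geq\phi(p)+\gamma^L(1-\phi(p)-A/L).
\]
If $L\geq2A/(1-\rho)$ and $\phi(p)\leq\rho$, then the last term is at least $\gamma^L(1-\rho)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{szemeredi}]
Take $X=[n]$, $\theta=n^{-1/(k-1)}$, $\rho=\delta$ and $\rho_0=\delta/2$. Let $\cG$ consist of the $k$-term progressions, of which there are at most $n^2$. Condition (ii) is supplied by Theorem \ref{known}.
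\end{proof}

The same proof applies to the other arithmetic density theorems of \cite{CG}. For homothetic copies of a fixed $k$-point set in $\mathbb{Z}_n^d$ there is a sharp threshold of order $n^{-1/(k-1)}$. For $k$-term progressions whose common difference is a $d$th power there is one of order $n^{-1/((k-1)d)}$. In both cases we take $k\geq3$, and $n$ is prime as in \cite{CG}.

\subsection{Tur\'an's theorem}

We now return to our standard notation, with free meaning $H$-free. If $H$ is not tight, then each edge of $G_\theta$ lies in an unbounded number of copies of $H$, and no edge can be expected to become isolated. We shall instead isolate edges from the tight parts of $H$, and control the remaining parts by means of a dense structure.

If two tight subgraphs $F$ and $F'$ share an edge, then
\[
f(F\cup F')\leq f(F)+f(F')-f(F\cap F')\leq\nu,
\]
so their union is tight. The maximal tight subgraphs $F_1,\dots,F_l$ therefore partition the edges of $H$. We call them \emph{blocks}. A union of two or more blocks is not tight. Write $V_i=V(F_i)$, $v_i=|V_i|$, $V=V(H)$ and $v=|V|$.

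We need the hypergraph removal lemma \cite{G07,NRS,RS} in the following form.

\begin{theorem}\label{removal}
For every $\delta>0$ there is $\eta>0$ with the following property. Suppose that $C_i\subset[n]^{V_i}$ for $1\leq i\leq l$, and that at most $\eta n^v$ maps $\psi:V\to[n]$ satisfy $\psi|_{V_i}\in C_i$ for every $i$. Then there are sets $R_i\subset C_i$, with $|R_i|\leq\delta n^{v_i}$, such that no map satisfies $\psi|_{V_i}\in C_i\setminus R_i$ for every $i$.
\end{theorem}

When the $V_i$ are distinct sets of the same size, this is the partite removal lemma as stated in \cite{T}. In general, add private dummy coordinates to each $V_i$ to reach that situation, and put an element of $C_i$ into $R_i$ if all its extensions to the dummy coordinates are removed.

Containers and removal are often used together (see \cite{BMS}). The feature of the next lemma is that they are applied to the copies of the blocks rather than to the edges, which makes the number of containers $\eu^{o(N)}$.

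\begin{lemma}\label{templates}
Suppose that $l\geq2$, and let $\delta>0$. There is a collection of $\eu^{o(N)}$ sequences $(T_i,R_i)_{i\leq l}$, which we call \emph{templates}, with $T_i,R_i\subset[n]^{V_i}$ and $|R_i|\leq\delta n^{v_i}$, such that the following hold.
\begin{enumerate}
\item[(i)] For each template, no map $\psi:V\to[n]$ satisfies $\psi|_{V_i}\in T_i$ for every $i$.
\item[(ii)] For each $H$-free $I\subset X$ there is a template such that, for every $i$, all embeddings of $F_i$ into $I$ belong to $T_i\cup R_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define an $l$-partite $l$-uniform hypergraph $\mathcal K$ whose vertex classes are all copies of $[n]^V$. Let $(\psi_1,\dots,\psi_l)$ be an edge if there is an injection $\psi:V\to[n]$ that agrees with $\psi_i$ on $V_i$ for each $i$. (The other coordinates of $\psi_i$ serve only to make the classes equally large.) Each injection gives $M=\prod_in^{v-v_i}$ edges, and the average degree is $(1+o(1))M$.

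Consider $j\geq2$ vertices in distinct classes, indexed by a set $E$, and let $F=\bigcup_{i\in E}F_i$. These vertices lie in at most $n^{v-v_F}\prod_{i\notin E}n^{v-v_i}$ edges. Since the blocks are tight and edge-disjoint, $\sum_{i\in E}v_i=j\nu+e_F/m$, so this number equals
\[
Mn^{-(j-1)(v-\nu)-(f(F)-\nu)}=o(M\tau^{j-1}),\qquad\text{where }\tau=n^{\nu-v-\omega}.
\]
Take $\eta$ from Theorem \ref{removal}, and apply Theorem \ref{containers} with $\eta/2$. We obtain $\exp(O(Nn^{-\omega}\log n))$ containers.

Given a container, let $C_i$ be the set of maps $V_i\to[n]$ all of whose extensions to $V$ lie in the $i$th class of the container. At most $\eta n^v/2$ injections, and hence at most $\eta n^v$ maps, have all their restrictions in the sets $C_i$. Take $R_i$ from Theorem \ref{removal} and set $T_i=C_i\setminus R_i$. This gives (i).

If $I$ is $H$-free, take from the $i$th class all maps that restrict to an embedding of $F_i$ into $I$. The resulting set is independent in $\mathcal K$, and a container for it gives (ii).
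\end{proof}

\begin{proof}[Proof of Theorem \ref{turan}]
Let $\rho=\pi(H)+\epsilon$ and $\rho_0=\pi(H)+\epsilon/2$. Condition (ii) of Lemma \ref{criterion} follows from Theorem \ref{known}. Condition (i) follows by deleting an edge from each copy of a densest subgraph. If $l=1$, then $H$ is tight and Theorem \ref{bounded} applies. So let $l\geq2$, and let us verify (iii) for given $c$, $C$ and $\gamma$. We may assume that $C\geq1$.

By the supersaturation theorem of Erd\H os and Simonovits \cite{ES}, every $Y\subset X$ of density at least $\pi(H)+\epsilon/4$ admits $\Omega(n^v)$ embeddings of $H$. Let $\lambda$ be the constant that Lemma \ref{packing} provides for such sets and for $c$. Let $\cG$ be the family of copies in $X$ of the blocks with at least two edges, and let $U=G_p$. Since blocks are tight, $\E\Sigma(U)\leq AN$ for some constant $A$. Fix $L\geq\max\{1,2A/\lambda\}$, and then a constant $\delta_1>0$ that is small in terms of all the constants so far.

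Apply Lemma \ref{templates} with $\delta=\delta_1/(\eu^2C^{e_H})$. For each template, let $Y$ be the set of $y\in X$ such that, whenever $F_i$ is a single edge, all bijections from $V_i$ to $y$ belong to $T_i$. With high probability $\ex(U)\geq(\pi(H)+3\epsilon/8)p|X|$, by (\ref{concentration}), and the following hold for every template.
\begin{enumerate}
\item[(a)] For each $i$, the graph $U$ contains fewer than $\delta_1N$ edge-disjoint copies of $F_i$ that are images of embeddings in $R_i$.
\item[(b)] $|U\cap Y|\leq p|Y|+\delta_1N$.
\item[(c)] If $Y$ has density at least $\pi(H)+\epsilon/4$, then every $H$-free subgraph of $U$ omits at least $\lambda N$ edges of $U\cap Y$.
\end{enumerate}
Indeed, for a given template these fail with probability $\eu^{-\Omega(N)}$, by Lemma \ref{disjoint}, Chernoff's inequality and Lemma \ref{packing} respectively.

Suppose that all this holds. Let $I$ be a largest $H$-free subgraph of $U$, and take its template. For each $i$, delete from $I$ the edges of a maximal edge-disjoint family of copies of $F_i$ coming from $R_i$, and call the result $I'$. By (a), we have deleted at most $e_H\delta_1N$ edges. Every embedding of $F_i$ into $I'$ belongs to $T_i$, and in particular $I'\subset Y$. By (b),
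\[
p|Y|\geq|I|-(e_H+1)\delta_1N\geq(\pi(H)+\epsilon/4)p|X|,
\]
since $\delta_1$ is small. By (c), the set $W=(U\cap Y)\setminus I$ has at least $\lambda N$ elements.

Let $U'=U_{1-\gamma}$, and let $I''$ consist of $I'\cap U'$ together with the elements of $W\cap U'$ that are isolated in $U'$. If $F_i$ has at least two edges, then any embedding of $F_i$ into $I''$ avoids the isolated edges, so it is an embedding into $I'$ and belongs to $T_i$. If $F_i$ is a single edge, then any such embedding belongs to $T_i$ because $I''\subset Y$. By property (i) of a template, $I''$ is $H$-free.

In the unlikely event that one of our assumptions about $U$ fails, we simply take $I''=I\cap U'$. Lemma \ref{isolated} now gives
\[
\frac{\E\,\ex(U')}{1-\gamma}\geq\E\,\ex(U)-e_H\delta_1N+\gamma^L\bigl(\lambda-o(1)-A/L\bigr)N\geq\E\,\ex(U)+\gamma^L\lambda N/4,
\]
again because $\delta_1$ is small. Dividing by $p|X|\leq CN$, we obtain (iii) with $\kappa=\gamma^L\lambda/(4C)$.
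\end{proof}

\section{Concluding remarks}\label{conclusion}

The most important question that we leave open is whether $c(n)$ tends to a limit in Theorems \ref{graphs}, \ref{hypergraphs}, \ref{turan} and \ref{szemeredi}. For the Ramsey property this is asked in \cite{FKSS}, and we have not been able to decide it even for triangles. In models where the constraints are chosen independently, such limits can sometimes be obtained by interpolation, as in \cite{BGT}; convergence of the threshold for 2-colouring a random hypergraph was recently proved by Zakharov \cite{Z}. Interpolation rests on the convexity of $x\mapsto x^h$. Here the role of that function would be played by the density of $H$ in a weighted graph, which is not convex in the weights, so a new idea seems to be required.

Theorem \ref{graphs} and the results of \cite{FKr} together decide, for every connected graph and every number of colours, whether the Ramsey threshold is sharp. For hypergraphs the picture is less complete. It would be good to characterize the tame $k$-graphs, and to treat those that have $m_k(H)\leq1$ but are not strictly $k$-balanced.

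Finally, Lemma \ref{clique} depends on our being able to permute the vertices of $S$ while fixing everything else. There is no such symmetry in the integers, and our argument does not show that the thresholds for the theorems of van der Waerden and Schur in $[n]_p$ are sharp. Nor have we considered the sharpness of the stability and removal theorems of \cite{CG}.

\end{document}
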